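# Uniform stabilization of waves on compact manifolds by localized superlinear damping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_{tt}-\Delta u+a(x)g(u_t)=0$ on a closed manifold of dimension $d\ge2$. When $a$ vanishes on an open set, the known decay estimates that are uniform on bounded sets of the energy space require $g$ to grow linearly at infinity. We remove this restriction. For every smooth $a\ge0$ satisfying the geometric control condition, we prove uniform decay for feedbacks of any order $p\ge1$ with $(d-2)p\le d+2$. On surfaces this allows every $p\ge1$. The range of $p$ and the resulting polynomial rates are optimal. Some regularity of $a$ is necessary: for every odd superlinear $g$, uniform decay fails for some continuous $a$ satisfying the geometric control condition.

## 1. Introduction

Let $M$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $d\ge2$. Let $0\le a\in L^\infty(M)$. Let $g:\mathbb R\to\mathbb R$ be continuous and nondecreasing, with $sg(s)>0$ for $s\ne0$. We write $\Box=\partial_t^2-\Delta$ and consider

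$$\Box u+a(x)g(u_t)=0,\qquad E_u(t)=\frac12\int_M\big(|u_t|^2+|\nabla u|^2\big)\,dx. \tag{1}$$

Solutions are understood in the usual monotone-operator sense [B]. Put $\Gamma(s)=\int_0^sg$ and $J(v)=\int_Ma\,\Gamma(v)$ for $v\in H^1(M)$, and read (1) as $\Box u+\partial J(u_t)\ni0$. Smooth data give a unique strong solution in $W^{1,\infty}_{\rm loc}(H^1)\cap W^{2,\infty}_{\rm loc}(L^2)$. Finite-energy solutions are limits of these in $H^1\times L^2$, locally uniformly in time. Under the growth assumption of Theorem 1 below, $\partial J(v)=ag(v)$ for every $v\in H^1$.

Define the worst-case energy

$$\mathcal E_R(t)=\sup\{E_u(t):E_u(0)\le R\}.$$

We call (1) *uniformly stable* if $\mathcal E_R(t)\to0$ as $t\to\infty$ for every $R$. We use the geometric control condition in the following form.

**(GCC)** There are an open set $\omega$ and $a_0,T_0>0$ such that $a\ge a_0$ a.e. on $\omega$, and every geodesic segment of length $T_0$ meets $\omega$.

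### Known results

*Linear growth at infinity.* Cavalcanti, Domingos Cavalcanti, Fukuoka and Soriano [CDFS1] proved uniform stability on surfaces in $\mathbb R^3$, with the rates of Lasiecka and Tataru [LT]. They assumed curvature conditions on the undamped region, and

$$k|s|\le|g(s)|\le K|s|\qquad(|s|\ge1). \tag{2}$$

Their geometric conditions make $|x-x^0|^2$ uniformly convex along geodesics in the undamped region, so they imply (GCC). The same authors later treated general surfaces and manifolds, with damping regions of arbitrarily small measure [CDFS2, CDFS3].

For linear $g$, (GCC) gives exponential decay [RT, BLR]. Linear observability can be transferred to nonlinear feedbacks satisfying (2); see [AA, D]. Thus (GCC) together with (2) is known to suffice.

*Superlinear growth at infinity.* If $a$ is bounded below everywhere, uniform decay for $g(s)=|s|^{p-1}s$ with $p>1$ and $(d-2)p\le d+2$ is classical; see [HZ]. For larger $p$ and more regular data, see [HT].

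For localized damping, rates were obtained in [N, Te, LTo, To, CDGO], among others. In the superlinear case they concern solutions with additional regularity, and the constants depend on norms stronger than the energy. I know of no result in dimension $d\ge2$ that proves or disproves uniform stability for these exponents when $a$ satisfies (GCC) and vanishes on an open set.

### New results

Write $\mathcal C^0=L^\infty$. For $\alpha=l+\theta$, with $l\ge0$ an integer and $0<\theta\le1$, write $\mathcal C^\alpha=C^{l,\theta}$. We replace (2) by the following hypothesis.

**(G$_p$)** For $|s|\ge1$ we have $k\gamma(|s|)\le|g(s)|\le K\gamma(|s|)$, where $k,K>0$ and $\gamma:(0,\infty)\to(0,\infty)$ is such that $\gamma(s)/s$ is nondecreasing and $\gamma(s)/s^p$ is nonincreasing.

The main example is $\gamma(s)=s^p$. Condition (G$_1$) is exactly (2).

As in [LT], fix a continuous, concave, increasing function $\Psi_0$ on $[0,\infty)$ with $\Psi_0(0)=0$ and $\Psi_0(sg(s))\ge s^2+g(s)^2$ for $|s|\le1$. Set

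$$\Psi(s)=\Psi_0(s)+s+s^{2p/(p+1)}.$$

**Theorem 1.** *Let $1\le p<\infty$ and $(d-2)p\le d+2$. Assume (G$_p$), (GCC), and $a\in\mathcal C^{d(p-1)/2}$. There are $T,C>0$, independent of the solution, such that every finite-energy solution of (1) satisfies*

$$E_u(0)\le C\,\Psi\big(E_u(0)-E_u(T)\big). \tag{3}$$

*Consequently (1) is uniformly stable, and*

$$E_u(t)\le S(t/T-1)\quad(t\ge T),\qquad\text{where } S'+\Psi^{-1}(S/C)=0,\quad S(0)=E_u(0). \tag{4}$$

For smooth surfaces, the case $p=1$ contains the main theorem of [CDFS1]. What is new is the superlinear case. On a surface, for instance, a Lipschitz coefficient suffices for the quadratic feedback $|u_t|u_t$. No condition is imposed on the way $a$ vanishes.

**Theorem 2.** *Let $g$ be odd.*

(a) *Suppose $\limsup_{s\to\infty}g(s)/s=\infty$. For every nonempty open $O\subset M$ there is a continuous $b\ge0$, compactly supported in $O$, such that $\mathcal E_1\equiv1$ whenever $a=b$ on $O$. If $g(s)\ge ks^p$ for large $s$, with $p>1$, one can take $b\in\mathcal C^\alpha$ for any prescribed $\alpha<(d-1)(p-1)/4$.*

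(b) *Assume (GCC). Then $\mathcal E_1\equiv1$ if $\liminf_{s\to\infty}g(s)/s=0$. The same holds if $d\ge3$ and $\limsup_{s\to\infty}g(s)s^{-(d+2)/(d-2)}=\infty$.*

(c) *If $|g(s)|\le K|s|^\nu$ near $0$, with $\nu>1$, then $\mathcal E_R(t)\ge c_R(1+t)^{-2/(\nu-1)}$ for every $R>0$.*

In (a), the coefficient is arbitrary outside $O$. If $O$ is a suitable small ball, $a$ can therefore satisfy (GCC), or the geometric hypotheses of [CDFS1]. Combining (a) and (b) with Theorem 1, an odd feedback is uniformly stabilizing for *all* bounded coefficients satisfying (GCC) if and only if (2) holds. To go beyond (2), one must assume more about $a$.

For pure powers $p\ge1$ we can take $\Psi_0(s)=2s^{2/(p+1)}$. The two theorems then give a complete answer for smooth coefficients.

**Corollary.** *Let $0\le a\in C^\infty(M)$ satisfy (GCC), and let $g(s)=|s|^{p-1}s$ with $p>0$. Then (1) is uniformly stable if and only if $p\ge1$ and $(d-2)p\le d+2$. For $p>1$ in this range,*

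$$c_R(1+t)^{-2/(p-1)}\le\mathcal E_R(t)\le C_R(1+t)^{-2/(p-1)}.$$

The lower bound concerns the worst case, not an individual solution. We do not determine the exact regularity threshold for $a$, which lies between $(d-1)(p-1)/4$ and $d(p-1)/2$.

### Method

To exploit (GCC), one must bound $\int a\,g(u_t)\,Qu_t$ for a pseudodifferential operator $Q$. The dissipation controls $u_t$ in a weighted space such as $L^{p+1}(a\,dt\,dx)$. But $Q$ need not be bounded on that space, because $a$ vanishes.

We decompose in *time* frequency, which commutes with $a$, and work on balls whose radius is one wavelength. On the balls that matter, one of three things happens:

1. The work of the source dominates the local energy.
2. The wave is spread over the ball, and the weight $a$ detects it.
3. The weight is negligibly small.

Proposition 5 makes this precise.

## 2. The weighted measure

In Sections 2–5 we assume the hypotheses of Theorem 1 and set

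$$q=p+1,\qquad q'=\frac{q}{q-1},\qquad \alpha=\frac{d(q-2)}2,\qquad n=d+1.$$

Then $H^1(M)\subset L^q(M)$. Give $X=\mathbb R\times M$ the product metric, and put $d\mu=a\,dt\,dx$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and pairing of $L^2(X)$, and $\|\cdot\|_{s,\mu}$ for the norm of $L^s(\mu)$. The parameter $h>0$ is small, and constants do not depend on it.

**Lemma 3.** *Let $\kappa>0$. If $Y\subset B(z,h)\subset X$ has volume $|Y|\ge\kappa h^n$, then for all $R\ge1$,*

$$\|a\|_{L^\infty(B(z,Rh))}\le C_\kappa R^\alpha\big(h^{-n}\mu(Y)+h^\alpha\big).$$

*Proof.* This is trivial if $\alpha=0$, or if $Rh$ exceeds a fixed small constant. Otherwise use normal coordinates $\xi$ centred at $z$. There is a Taylor polynomial $\Pi$, of degree less than $\alpha$, with $|a-\Pi|\le C|\xi|^\alpha$.

Consider the polynomials of degree less than $\alpha$ whose supremum norm on the unit ball is $1$. By compactness, the measure of the subset of the unit ball where such a polynomial has modulus less than $\varepsilon$ tends to $0$ with $\varepsilon$, uniformly. After rescaling, this gives

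$$\sup_{B(z,h)}|\Pi|\le C_\kappa h^{-n}\int_Y|\Pi|\le C_\kappa\big(h^{-n}\mu(Y)+h^\alpha\big).$$

Finally, $\sup_{B(z,Rh)}|\Pi|\le CR^\alpha\sup_{B(z,h)}|\Pi|$, and $|a-\Pi|\le C(Rh)^\alpha$ on $B(z,Rh)$. ∎

The measure $\mu$ need not be doubling. We therefore use the modified maximal function of Nazarov, Treil and Volberg [NTV],

$$\mathcal MF(z)=\sup_{B\ni z,\ \mu(B)>0}\frac1{\mu(3B)}\int_B|F|\,d\mu,$$

where $B$ ranges over open balls. By the Vitali covering lemma and Marcinkiewicz interpolation, $\mathcal M$ is bounded on $L^s(\mu)$ for $1<s\le\infty$.

Fix a real $\varphi\in C_c^\infty((1/2,2))$ with $\sum_{h\in2^{\mathbb Z}}\varphi(h\tau)^2=1$ for $\tau>0$. Put $\tilde\varphi(\tau)=\varphi(\tau)/\tau$ and $F_h=\varphi(hD_t)F$, where $D_t=-i\partial_t$. With sums over $h\in2^{\mathbb Z}$, define the sublinear operators

$$\mathcal S_1y=\Big(\sum_h|\varphi(hD_t)y|^2\Big)^{1/2}+\Big(\sum_h|\tilde\varphi(hD_t)y|^2\Big)^{1/2},$$

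$$\mathcal S_2F=\Big(\sum_h|F_h|^2\Big)^{1/2}+\Big(\sum_h(\mathcal MF_h)^2\Big)^{1/2}.$$

**Lemma 4.** *$\mathcal S_1$ is bounded on $L^s(\mu)$ for $1<s<\infty$, and $\mathcal S_2$ is bounded on $L^s(\mu)$ for $1<s\le2$.*

*Proof.* Apply the one-dimensional Littlewood–Paley inequality in $t$ for each $x$, and integrate against $a(x)\,dx$. This bounds $\mathcal S_1$, and also $\Sigma=(\sum_h|F_h|^2)^{1/2}$.

The remaining term is an easy case of the Fefferman–Stein inequality, which we prove for $\mu$. Put $Z_h=|F_h|^{2/s}\Sigma^{1-2/s}$, with $Z_h=0$ where $\Sigma=0$. Then $\sum_hZ_h^s=\Sigma^s$ and $|F_h|=Z_h^{s/2}\Sigma^{1-s/2}$. Hölder's inequality gives $(\mathcal MF_h)^2\le(\mathcal MZ_h)^s(\mathcal M\Sigma)^{2-s}$. A second application gives

$$\int\Big(\sum_h(\mathcal MF_h)^2\Big)^{s/2}d\mu\le\Big(\sum_h\|\mathcal MZ_h\|_{s,\mu}^s\Big)^{s/2}\Big(\|\mathcal M\Sigma\|_{s,\mu}^s\Big)^{1-s/2}\le C\|\Sigma\|_{s,\mu}^s.\qquad∎$$

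## 3. The multiplier estimate

Call a family of operators $Q=Q_h$ on $M$ *admissible* if its kernels satisfy

$$|(h\nabla_x)^lQ(x,y)|\le C_Nh^{-d}\big(1+\operatorname{dist}(x,y)/h\big)^{-N}\qquad(l\le2,\ N\ge0).$$

Semiclassical quantizations of symbols in $C_c^\infty(T^*M)$ are admissible. So are the operators $\phi(-h^2\Delta)$ with $\phi\in C_c^\infty(\mathbb R)$; see [Z, Chapter 14]. Admissible families are uniformly bounded on $L^2$ by Schur's test.

**Proposition 5.** *Let $v\in L^2(\mathbb R;H^1(M))$ have time frequencies in $[1/(2h),2/h]$. Suppose that*

$$h\Box v=f=aF+r,\qquad F\in L^{q'}(\mu),\quad r\in L^2(X).$$

*If $Q$ is admissible, then*

$$|(f,Qv)|\le C\Big(\int|v|\big(|F|+\mathcal MF\big)\,d\mu+\|r\|\|v\|+\|F\|_{q',\mu}\big(\|v\|+\|v\|_{L^\infty_tL^2_x}\big)\Big). \tag{5}$$

*Proof.* By the frequency localization, $v$, $Qv$ and their time derivatives lie in $(L^2\cap L^\infty)(\mathbb R;H^1)\subset L^2(X)\cap L^q(X)$. This justifies the pairings below. Since $|(r,Qv)|\le C\|r\|\|v\|$, it suffices to bound $(aF,Qv)$.

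**Local amplitudes.** Choose a maximal $h$-separated set $\{z_i\}\subset X$. The balls $B_i=B(z_i,h)$ cover $X$, and the balls $2B_i$ have bounded overlap. Take a partition of unity $\chi_i\ge0$, supported in $2B_i$, with $|(h\nabla_{t,x})^l\chi_i|\le C$ for $l\le2$. Put $R_{ij}=1+\operatorname{dist}(z_i,z_j)/h$. Then

$$R_{ik}\le R_{ij}R_{jk},\qquad\sup_j\sum_iR_{ij}^{-n-1}\le C. \tag{6}$$

Set $L=2n+\alpha+1$ and

$$A_i^2=h^{-n}\int_{B_i}|v|^2,\qquad A_i^*=\max_jR_{ij}^{-L}A_j.$$

This is a discrete version of Peetre's maximal function. The maximum exists because $(A_j)\in\ell^2$.

For each $i$, choose a maximizing index $j=j(i)$. For every $k$, (6) gives $A_k\le(R_{ik}/R_{ij})^LA_j\le R_{jk}^LA_j$. Therefore

$$A_i^*=R_{ij}^{-L}A_j,\qquad A_j^*=A_j\qquad\text{for }j=j(i). \tag{7}$$

By the frequency localization, $(h\partial_t)^lv(t)=\int k_l(s)v(t-hs)\,ds$ for fixed Schwartz functions $k_l$. Combine this with the kernel bound for $Q$ and the inequality $A_k\le R_{ik}^LA_i^*$. For $l\le2$ we obtain

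$$\int_{2B_i}|(h\partial_t)^lv|^2\le Ch^n(A_i^*)^2,\qquad\sup_{2B_i}|(h\nabla_{t,x})^lQv|\le CA_i^*. \tag{8}$$

Write $(aF,Qv)=\sum_iI_i$, where $I_i=(aF,\chi_iQv)$. By (8),

$$|I_i|\le CA_i^*\int_{2B_i}|F|\,d\mu. \tag{9}$$

The equation also gives $I_i=(v,h\Box(\chi_iQv))-(r,\chi_iQv)$. Hence, again by (8),

$$|I_i|\le Ch^{n-1}(A_i^*)^2+\int\chi_i|r||Qv|. \tag{10}$$

We now divide the indices $i$ into three classes. Write $j=j(i)$, $R=R_{ij}$ and $e_j=\int_{2B_j}|f||v|$.

**Class 1: $h^{n-1}A_j^2\le e_j$.** By (7), the first term in (10) is at most $CR^{-2L}e_j$. By (6) and bounded overlap, this class contributes at most

$$C\int|f||v|+C\|r\|\|v\|\le C\int|v||F|\,d\mu+C\|r\|\|v\|.$$

**The other indices.** Suppose $e_j<h^{n-1}A_j^2$. Let $\zeta$ be a cutoff supported in $2B_j$, equal to $1$ on $B_j$, with $|h\nabla\zeta|\le C$. Test $h^2\Box v=hf$ against $\zeta^2v$ and integrate by parts in $x$. This gives

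$$\int_{B_j}|h\nabla_xv|^2\le C\int_{2B_j}\big(|v|^2+|h^2v_{tt}|^2\big)+Che_j.$$

Since $A_j^*=A_j$, (8) now yields $\int_{B_j}|h\nabla_{t,x}v|^2\le Ch^nA_j^2$. By Sobolev's inequality on $B_j$,

$$\|v\|^2_{L^{2n/(n-2)}(B_j)}\le Ch^{n-2}A_j^2.$$

Let $Y_j=\{z\in B_j:|v(z)|\ge cA_j\}$, where $c>0$ is fixed with $c^2|B_j|\le h^n/2$. Then

$$\tfrac12h^nA_j^2\le\int_{Y_j}|v|^2\le C|Y_j|^{2/n}h^{n-2}A_j^2.$$

Thus $|Y_j|\ge\kappa h^n$ for a fixed $\kappa>0$, and Lemma 3 applies to $Y_j$. We split these indices according to the size of $\mu(Y_j)$.

**Class 2: $\mu(Y_j)\ge h^{n+\alpha}$.** The ball $B=B(z_j,2Rh)$ contains $2B_i$ and $B_j$. Lemma 3 gives $\mu(3B)\le CR^{n+\alpha}\mu(Y_j)$. For every $z\in Y_j$, (7) and (9) therefore imply

$$|I_i|\le CR^{-L}A_j\,\mu(3B)\,\mathcal MF(z)\le CR^{-n-1}\mu(Y_j)\,|v(z)|\,\mathcal MF(z).$$

Averaging over $Y_j$ with respect to $\mu$, we get

$$|I_i|\le CR^{-n-1}\int_{B_j}|v|\,\mathcal MF\,d\mu.$$

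By (6), this class contributes at most $C\int|v|\,\mathcal MF\,d\mu$.

**Class 3: $\mu(Y_j)<h^{n+\alpha}$.** Lemma 3 gives $\mu(2B_i)\le CR^\alpha h^{n+\alpha}$. By (7) and (9),

$$|I_i|\le CR^{-L}A_j\,(R^\alpha h^{n+\alpha})^{1/q}\,\|F\|_{L^{q'}(2B_i,\mu)}.$$

By Hölder's inequality and (6), this class contributes at most

$$C\|F\|_{q',\mu}\Big(\sum_jh^{n+\alpha}A_j^q\Big)^{1/q}.$$

Now $A_j^2\le2h^{-d}\|v\|^2_{L^\infty L^2}$ and $\sum_jh^nA_j^2\le C\|v\|^2$. Because $\alpha=d(q-2)/2$, it follows that

$$\sum_jh^{n+\alpha}A_j^q\le C\|v\|_{L^\infty L^2}^{q-2}\|v\|^2.$$

Adding the three contributions proves (5). ∎

## 4. A linear observability inequality

**Proposition 6.** *Let $w\in H^1(X)$ be real and compactly supported. Suppose $\Box w=aF+r$, with $F\in L^{q'}(\mu)$ and $r\in L^2(X)$. Then*

$$\|w_t\|^2\le C\Big(\|w_t\|_{2,\mu}^2+\|r\|^2+\|F\|_{q',\mu}^2+\int\mathcal S_1(w_t)\,\mathcal S_2F\,d\mu\Big). \tag{11}$$

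*The constant does not depend on the support of $w$.*

*Proof.* **Step 1: one high frequency.** Let $v=h^{-1}\varphi(hD_t)w$, so that $h\Box v=f:=aF_h+r_h$. Put $P=-h^2\Delta$. We use the standard escape-function argument.

Let $x(s)=x(s;x,\xi)$ be the unit-speed geodesic determined by $(x,\xi)\in T^*M\setminus0$. By (GCC) and compactness of the unit cosphere bundle, there is $0\le b_0\in C_c^\infty(\omega)$ with $\int_0^{T_0}b_0(x(s))\,ds\ge T_0$ for all $(x,\xi)$. Note that $b_0\le Ca$. Define

$$e(x,\xi)=\frac1{T_0}\int_0^{T_0}(T_0-s)\,b_0(x(s))\,ds.$$

Integration by parts shows that its derivative along the geodesic flow is

$$\{|\xi|,e\}=-b_0+\frac1{T_0}\int_0^{T_0}b_0(x(s))\,ds\ge1-b_0.$$

Choose $\beta\in C_c^\infty((0,\infty))$ with $0\le\beta\le1$ and $\beta=1$ on $[1/4,4]$. Let $Q$ be a self-adjoint quantization of $\beta(|\xi|)e/(2|\xi|)$. The operator $\frac ih[P,Q]-\beta(\sqrt P)+b_0$ has nonnegative principal symbol. By the sharp Gårding inequality [Z], it is bounded below by $-Ch$. Since $(v_{tt},Qv)$ is real,

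$$\big|\big(\tfrac ih[P,Q]v,v\big)\big|=\tfrac2h|\operatorname{Im}(Pv,Qv)|=2|\operatorname{Im}(f,Qv)|.$$

Consequently

$$(\beta(\sqrt P)v,v)\le C\|v\|_{2,\mu}^2+2|(f,Qv)|+Ch\|v\|^2. \tag{12}$$

Next put $\sigma(\lambda)=\operatorname{sgn}(\lambda-1)(1-\beta(\lambda))$. For $\lambda\ge0$ and $\tau\in[1/2,2]$,

$$(\lambda^2-\tau^2)\sigma(\lambda)\ge\tfrac3{16}(1-\beta(\lambda)).$$

The operator $Q'=1-\sigma(\sqrt P)$ is a $C_c^\infty$ function of $P$, so it is admissible. Since $h^2\Box=P-(hD_t)^2$, the spectral theorem gives

$$\tfrac3{16}\big((1-\beta(\sqrt P))v,v\big)\le h\,|(f,v-Q'v)|. \tag{13}$$

For $h\le h_0$ small, (12) and (13) imply

$$\|v\|^2\le C\big(\|v\|_{2,\mu}^2+|(f,v)|+|(f,Qv)|+|(f,Q'v)|\big). \tag{14}$$

The frequency localization and the energy identity for $h\Box v=f$ give

$$\|v\|_{L^\infty L^2}^2\le C\|hv_t\|_{L^\infty L^2}^2\le C\int|f||hv_t|\le C\int|F_h||hv_t|\,d\mu+C\|r_h\|\|v\|.$$

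Apply Proposition 5 in (14), use this last bound, and absorb $\|v\|^2$ by Young's inequality. The result is

$$\|v\|^2\le C\Big(\|v\|_{2,\mu}^2+\|r_h\|^2+\|F_h\|_{q',\mu}^2+\int\big(|v|+|hv_t|\big)\big(|F_h|+\mathcal MF_h\big)\,d\mu\Big). \tag{15}$$

**Step 2: summation.** We have $|v|=|\tilde\varphi(hD_t)w_t|$ and $hv_t=\varphi(hD_t)w_t$. Sum (15) over dyadic $h\le h_0$.

The first two terms on the right are summed by Plancherel's theorem in $t$. For the third, $q'\le2$, so Minkowski's inequality and Lemma 4 give

$$\sum_h\|F_h\|_{q',\mu}^2\le\|\mathcal S_2F\|_{q',\mu}^2\le C\|F\|_{q',\mu}^2.$$

By Cauchy–Schwarz in $h$, the fourth terms sum to at most $\int\mathcal S_1(w_t)\,\mathcal S_2F\,d\mu$.

Since $w$ is real, the part of $\|w_t\|^2$ coming from time frequencies $|\tau|\ge\Lambda:=2/h_0$ is thus bounded by the right side of (11).

**Step 3: low frequencies.** Uniformly for $|\tau|\le\Lambda$,

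$$\|y\|_{H^1(M)}\le C\big(\|(\Delta+\tau^2)y\|_{H^{-1}(M)}+\|y\|_{L^2(\omega)}\big).$$

Otherwise, the elliptic estimate and Rellich's theorem would produce a nonzero Laplace eigenfunction vanishing on $\omega$. This contradicts elliptic unique continuation.

Apply the inequality to $y=\tau\hat w(\tau)$, square, and integrate:

$$\int_{|\tau|\le\Lambda}\|\tau\hat w\|_{L^2}^2\,d\tau\le C\Big(\int_{|\tau|\le\Lambda}\|\widehat{aF}\|_{H^{-1}}^2\,d\tau+\|r\|^2+\|w_t\|_{2,\mu}^2\Big).$$

By Hölder's inequality and the Hilbert-space-valued Hausdorff–Young inequality, the first term is at most $C\|aF\|^2_{L^{q'}(\mathbb R;H^{-1})}$. This is at most $C\|F\|^2_{q',\mu}$, because $L^{q'}(M)\subset H^{-1}(M)$ and $a$ is bounded. ∎

## 5. Proof of Theorem 1

To allow feedbacks that are not pure powers, we use a classical interpolation fact going back to Peetre.

**Lemma 7.** *Let $\mathcal T$ be sublinear and bounded on $L^{s_0}(\mu)$ and $L^{s_1}(\mu)$, where $1<s_0\le s_1<\infty$. Let $G\ge0$ satisfy $G(0)=0$, with $G(x)/x^{s_0}$ nondecreasing and $G(x)/x^{s_1}$ nonincreasing. Then*

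$$\int G(|\mathcal Tf|)\,d\mu\le C\int G(|f|)\,d\mu,$$

*where $C$ depends only on the exponents and the two operator bounds.*

*Proof.* We may assume $s_0<s_1$. Write $G(x)=x^{s_0}\rho(x^{s_1-s_0})$. Then $\rho(y)$ is nondecreasing and $\rho(y)/y$ is nonincreasing. So $\rho$ is within a factor $2$ of its least concave majorant. That majorant has the form $c_0+c_1y+\int\min(y,\lambda)\,d\pi(\lambda)$, with $c_0,c_1\ge0$ and $\pi$ a positive measure.

It therefore suffices to treat $G(x)=\min(x^{s_1},\lambda x^{s_0})$. Put $f_1=f\mathbf 1_{\{|f|^{s_1-s_0}\le\lambda\}}$ and $f_0=f-f_1$. Then

$$G(|\mathcal Tf|)\le2^{s_1}\big(|\mathcal Tf_1|^{s_1}+\lambda|\mathcal Tf_0|^{s_0}\big),\qquad G(|f|)=|f_1|^{s_1}+\lambda|f_0|^{s_0}.$$

Integrating proves the claim. ∎

The function $\gamma$ in (G$_p$) extends to an increasing homeomorphism of $[0,\infty)$. Normalize it by $\gamma(1)=1$, and put

$$G(x)=x\gamma(x),\qquad\tilde G(y)=y\gamma^{-1}(y).$$

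Lemma 7 applies to $G$ with exponents $(2,q)$, and to $\tilde G$ with exponents $(q',2)$. We have $xy\le G(x)+\tilde G(y)$ for $x,y\ge0$, and $G(x)\le x^2$ for $x\le1$. Moreover, (G$_p$) gives

$$s^2+G(|s|)+|g(s)|^{q'}+\tilde G(|g(s)|)\le C\,sg(s)\qquad(|s|\ge1). \tag{16}$$

**Setup.** Both sides of (3) are continuous in the data, so we may assume that $u$ is a strong solution. After subtracting a constant, $u(0)$ has mean zero. For $T\ge1$, put $E_0=E_u(0)$ and

$$D=E_0-E_u(T)=\int_{0<t<T}u_tg(u_t)\,d\mu,\qquad N=\int_{0<t<T,\ |u_t|\le1}\big(u_t^2+g(u_t)^2\big)\,d\mu.$$

Until $T$ is fixed, all constants are independent of $T$.

Choose $\chi\in C_c^\infty((0,1))$ with $0\le\chi\le1$ and $\chi=1$ on $[1/4,3/4]$. Set $\chi_T(t)=\chi(t/T)$ and $w=\chi_Tu$. Then $\Box w=aF+r$, where

$$F=-\chi_Tg(u_t)\mathbf 1_{\{|u_t|>1\}},\qquad r=2\chi_T'u_t+\chi_T''u-\chi_Tag(u_t)\mathbf 1_{\{|u_t|\le1\}}.$$

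Using $\|u(t)\|_{L^2}\le C(1+t)E_0^{1/2}$ and (16), we find

$$\|r\|^2\le C(E_0+N),\qquad\|F\|_{q',\mu}^{q'}+\int\tilde G(|F|)\,d\mu\le CD. \tag{17}$$

**Kinetic energy.** Let $y=\mathbf 1_{(0,T)}u_t$. By (16), $\int(y^2+G(|y|))\,d\mu\le C(N+D)$. Write

$$w_t=\mathcal Ky+\chi_T'u(0),\qquad\mathcal Ky(t)=\chi_T(t)y(t)+\chi_T'(t)\int_0^ty(s)\,ds.$$

The operator $\mathcal K$ is bounded on every $L^s(\mu)$, uniformly in $T$. By the Sobolev–Poincaré inequality, $\|\chi_T'u(0)\|_{s,\mu}\le CE_0^{1/2}$ for $s=2$ and $s=q$. Hence

$$\|w_t\|_{2,\mu}^2\le C(E_0+N+D).$$

Lemmas 4 and 7, together with (17), also give

$$\begin{aligned}
\int\mathcal S_1(w_t)\,\mathcal S_2F\,d\mu
&\le\int\big(G(\mathcal S_1\mathcal Ky)+\tilde G(\mathcal S_2F)\big)\,d\mu+\|\mathcal S_1(\chi_T'u(0))\|_{q,\mu}\|\mathcal S_2F\|_{q',\mu}\\
&\le C\big(N+D+E_0^{1/2}D^{1/q'}\big).
\end{aligned}$$

Proposition 6 now yields

$$\|w_t\|^2\le C\big(E_0+N+D+D^{2/q'}\big). \tag{18}$$

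**Potential energy.** Let $w^\perp$ be $w$ minus its spatial mean. Then $\|w^\perp\|\le C\|\nabla w\|$ and $\|w^\perp\|_{q,\mu}\le CT^{1/q}E_0^{1/2}$. Testing $\Box w=aF+r$ against $w^\perp$ gives

$$\|\nabla w\|^2\le\|w_t\|^2+C\|r\|\|\nabla w\|+CT^{1/q}D^{1/q'}E_0^{1/2}.$$

The energy is nonincreasing, and $w=u$ on $[T/4,3T/4]$. Combining the last inequality with (17) and (18), we obtain

$$T(E_0-D)\le\|w_t\|^2+\|\nabla w\|^2\le C_1\big(E_0+N+D+T^{2/q}D^{2/q'}\big).$$

Fix $T=C_1+1$. Then $E_0\le C(N+D+D^{2/q'})$.

With $m_T=\mu((0,T)\times M)$, Jensen's inequality and concavity give

$$N\le m_T\Psi_0(D/m_T)\le\max(1,m_T)\,\Psi_0(D).$$

Since $2/q'=2p/(p+1)$, this proves (3).

**Iteration.** Put $E_l=E_u(lT)$. By (3), $E_l-E_{l+1}\ge\Psi^{-1}(E_l/C)$. As long as the energy is positive, it follows that

$$\int_{E_{l+1}}^{E_l}\frac{ds}{\Psi^{-1}(s/C)}\ge1.$$

Summing gives $E_l\le S(l)$, and (4) follows by monotonicity. Finally, $S(t)$ tends to $0$ and is nondecreasing in $S(0)$. Thus (1) is uniformly stable. ∎

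## 6. Proof of Theorem 2

In this section $g$ is odd. All parts follow from one comparison principle.

**Lemma 8.** *Let $U$ be real and smooth on $[0,T]\times M$, with $\Box U=-a\Phi+\varrho$. Suppose that, for some $m>0$, we have $|U_t|\le m$ and $|\Phi|\le g(m)$ wherever $a>0$. Put*

$$\mathcal D=\int_0^T\!\!\int_Ma\big(g(m)|U_t|+m|\Phi|\big)\,dx\,dt+\|\varrho\|_{L^1(0,T;L^2)}^2.$$

*Then the solution $u$ of (1) with the same initial data as $U$ satisfies*

$$E_u(T)^{1/2}\ge E_u(0)^{1/2}-C\mathcal D^{1/2},$$

*with an absolute constant $C$.*

*Proof.* The subdifferential inequality for $J$ gives

$$\frac d{dt}E_{u-U}\le\int_Ma\big[\Gamma(U_t)-\Gamma(u_t)+\Phi(u_t-U_t)\big]+\|\varrho(t)\|_{L^2}\sqrt{2E_{u-U}}.$$

Where $a>0$ we have $\Gamma(U_t)\le g(m)|U_t|$. Also $\Gamma(s)\ge g(m)(|s|-m)_+$, so $\Phi s-\Gamma(s)\le m|\Phi|$ for all $s$. The bracket is therefore at most $g(m)|U_t|+2m|\Phi|$. Integrating gives $\sup_{[0,T]}E_{u-U}\le C\mathcal D$.

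Next, the energy identity for $U$ shows that $Z(t)=E_U(t)+\int_0^t\int_Mam|\Phi|$ satisfies $Z'\ge-\|\varrho(t)\|_{L^2}\sqrt{2Z}$. Hence $E_U(T)^{1/2}\ge E_U(0)^{1/2}-2\mathcal D^{1/2}$. The triangle inequality finishes the proof. ∎

To prove $\mathcal E_1(T)=1$, it thus suffices to find such functions $U$ with $E_U(0)=1$ and $\mathcal D$ arbitrarily small.

### Proof of (a)

We trap a standing wave of large amplitude by placing thin layers of damping at its nodes. The idea is suggested by the Borrmann effect in X-ray diffraction.

**Coordinates.** Take Fermi coordinates $(x_1,y)\in(-\ell,\ell)\times V$ relative to a small hypersurface, on a region with closure in $O$. The metric is $dx_1^2$ plus a metric in $y$ depending on $x_1$. Write the volume form as $\vartheta^2\,dx_1\,dy$. Then

$$\Delta(\vartheta^{-1}\phi)=\vartheta^{-1}(\partial_1^2\phi+\mathcal L\phi),$$

where $\mathcal L$ is a second-order operator with smooth coefficients and no $x_1$-derivatives.

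**One trapped wave.** Fix nonzero real functions $\psi\in C_c^\infty((-\ell/2,\ell/2))$ and $\eta\in C_c^\infty(\{|y|<1\})$. For $0<\delta<1/2$, $y_0\in V$ and small $W>0$, put

$$h=\delta W^2,\qquad A=W^{-(d-1)/2},\qquad\eta_W(y)=\eta\big((y-y_0)/W\big).$$

Choose a smooth staircase function $\Theta$ that is locally constant on $\{\operatorname{dist}(s,\pi\mathbb Z)\ge\delta\}$ and satisfies

$$|\Theta(s)-s|\le\pi,\qquad|\Theta'|\le C\delta^{-1},\qquad|\Theta''|\le C\delta^{-2}.$$

Set $\psi_h(x_1)=\psi(h\Theta(x_1/h))$. Its derivatives are supported in the layers $\operatorname{dist}(x_1/h,\pi\mathbb Z)\le\delta$. On these layers,

$$|\psi_h'|\le C/\delta,\qquad|\psi_h''|\le C/(\delta^2h),\qquad|\sin(x_1/h)|\le\delta. \tag{19}$$

Define

$$U=c\,hA\,\vartheta^{-1}\cos(t/h)\sin(x_1/h)\,\psi_h(x_1)\,\eta_W(y),$$

with $c>0$ chosen so that $E_U(0)=1$. As $W\to0$, we have $E_U(0)/c^2\to\frac14\|\psi\|_{L^2}^2\|\eta\|_{L^2}^2$, uniformly in $\delta$. So $c$ stays bounded.

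Direct calculation gives $\Box U=-\Xi+\varrho$, where

$$\Xi=cA\,\vartheta^{-1}\cos(t/h)\big(2\psi_h'\cos(x_1/h)+h\psi_h''\sin(x_1/h)\big)\eta_W.$$

The remainder $\varrho$ comes from $\mathcal L$, and satisfies $\|\varrho(t)\|_{L^2}\le Ch/W^2=C\delta$.

Take a smooth product cutoff $0\le\zeta\le1$, equal to $1$ on

$$\{|x_1|\le\ell/2,\ \ |y-y_0|\le W,\ \ \operatorname{dist}(x_1/h,\pi\mathbb Z)\le\delta\}$$

and supported in

$$\{|x_1|\le3\ell/4,\ \ |y-y_0|\le2W,\ \ \operatorname{dist}(x_1/h,\pi\mathbb Z)\le2\delta\}.$$

We can arrange $\|\zeta\|_{\mathcal C^\alpha}\le C_\alpha(\delta h)^{-\alpha}$. Also $|\operatorname{supp}\zeta|\le C\delta A^{-2}$, and $\zeta=1$ on the support of $\Xi$. By (19) and the definition of $U$, there is a constant $C_0$, independent of $\delta$ and $W$, such that

$$|\Xi|\le C_0A/\delta,\qquad|U_t|\le m:=C_0\delta A\quad\text{on }\operatorname{supp}\zeta.$$

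Put

$$\varepsilon=\delta^{-2}\,m/g(m),\qquad\Phi=\Xi/\varepsilon.$$

Then $|\Phi|\le g(m)$. Suppose $a=\varepsilon\zeta$ on the tube $(-\ell,\ell)\times\{|y-y_0|\le2W\}$. Then $a\Phi=\Xi$, and Lemma 8 applies with

$$\mathcal D\le2T\varepsilon\,m\,g(m)\,|\operatorname{supp}\zeta|+CT^2\delta^2\le C(T\delta+T^2\delta^2). \tag{20}$$

**A single coefficient.** Choose pairwise disjoint balls $V_l$, $l\ge2$, in a compact subset of $V$. Perform the construction with $\delta_l=2^{-l}$ and $y_0$ the centre of $V_l$.

As $W\to0$, the number $m$ takes every sufficiently large value. Since $\limsup g(m)/m=\infty$, we can choose $W_l$ so small that the tube lies over $V_l$, and such that $\varepsilon_l\le2^{-l}$. Then

$$b=\sum_l\varepsilon_l\zeta_l$$

is continuous, nonnegative and compactly supported in $O$. If $a=b$ on $O$, then (20) holds for every $l$. Letting $l\to\infty$ gives $\mathcal E_1(T)=1$ for every $T$.

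Finally, suppose $g(s)\ge ks^p$ for large $s$. For fixed $\delta$,

$$\|\varepsilon\zeta\|_{\mathcal C^\alpha}\le C_{\delta,\alpha}\,W^{(d-1)(p-1)/2-2\alpha}.$$

If $\alpha<(d-1)(p-1)/4$, we can therefore also arrange $\|\varepsilon_l\zeta_l\|_{\mathcal C^\alpha}\le2^{-l}$. Then $b\in\mathcal C^\alpha$. ∎

### Proof of (b)

Suppose first that $\liminf g(s)/s=0$. Fix $T$ and a unit-speed geodesic $x(t)$. The Gaussian beam construction [R] provides, for all small $h$, real smooth functions $U^h$ with $E_{U^h}(0)=1$ such that

$$\|\Box U^h\|_{L^1(0,T;L^2)}\to0,\qquad|\partial_tU^h|\le C_0h^{-d/4}e^{-c\operatorname{dist}(x,x(t))^2/h}.$$

Take $\Phi=0$ and $m=C_0h^{-d/4}$. Then $\|\partial_tU^h(t)\|_{L^1}\le Ch^{d/4}$, so

$$\mathcal D\le C_T\,g(m)/m+o(1).$$

This tends to $0$ along a suitable sequence.

Now suppose $d\ge3$ and $\limsup g(s)s^{-(d+2)/(d-2)}=\infty$. In a chart inside $\omega$, take the stationary function

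$$U=c\lambda^{(d-2)/2}\phi(\lambda x),$$

where $0\ne\phi\in C_c^\infty$ and $c$ normalizes the energy to $1$. The constant $c$ stays bounded as $\lambda\to\infty$. Put $\varrho=0$, and $\Phi=\Delta U/a$ on $\omega$ with $\Phi=0$ elsewhere. Then $|\Phi|\le C_0\lambda^{(d+2)/2}$. Given a large $m$, choose $\lambda$ with $C_0\lambda^{(d+2)/2}=g(m)$. We obtain

$$\mathcal D\le CTm\lambda^{-(d-2)/2}\le CT\,m\,g(m)^{-(d-2)/(d+2)}.$$

This also tends to $0$ along a suitable sequence. ∎

### Proof of (c)

Let $-\Delta\phi=\lambda^2\phi$, with $\lambda>0$ and $\phi\ne0$ real. Take $U=\varepsilon\cos(\lambda t)\phi$, $\Phi=\varrho=0$ and $m=\varepsilon\lambda\|\phi\|_\infty$. For small $\varepsilon$ we have $E_U(0)=c_0\varepsilon^2$ and $\mathcal D\le CT\varepsilon^{\nu+1}$.

Choose $\varepsilon^{\nu-1}=c/(1+T)$, with $c>0$ small depending on $R$. Then $E_u(0)\le R$, and Lemma 8 gives

$$E_u(T)\ge\tfrac14c_0\varepsilon^2=c_R(1+T)^{-2/(\nu-1)}.\qquad∎$$

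## References

[AA] F. Alabau-Boussouira, K. Ammari, *Sharp energy estimates for nonlinearly locally damped PDEs via observability for the associated undamped system*, J. Funct. Anal. 260 (2011).

[B] V. Barbu, *Nonlinear Semigroups and Differential Equations in Banach Spaces*, Noordhoff, 1976.

[BLR] C. Bardos, G. Lebeau, J. Rauch, *Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary*, SIAM J. Control Optim. 30 (1992).

[CDFS1] M. M. Cavalcanti, V. N. Domingos Cavalcanti, R. Fukuoka, J. A. Soriano, *Uniform stabilization of the wave equation on compact surfaces and locally distributed damping*, arXiv:0811.1204.

[CDFS2] The same authors, *Asymptotic stability of the wave equation on compact surfaces and locally distributed damping: a sharp result*, Trans. Amer. Math. Soc. 361 (2009).

[CDFS3] The same authors, *Asymptotic stability of the wave equation on compact manifolds and locally distributed damping: a sharp result*, Arch. Ration. Mech. Anal. 197 (2010).

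[CDGO] M. M. Cavalcanti, V. N. Domingos Cavalcanti, V. H. Gonzalez Martinez, T. Özsarı, *Decay rate estimates for the wave equation with subcritical semilinearities and locally distributed nonlinear dissipation*, arXiv:2011.13501.

[D] M. Daoulatli, *Rate of decay of solutions of the wave equation with arbitrary localized nonlinear damping*, Nonlinear Anal. 73 (2010).

[HT] A. Haraux, L. Tebou, *Energy decay estimates for the wave equation with supercritical nonlinear damping*, arXiv:2204.11494.

[HZ] A. Haraux, E. Zuazua, *Decay estimates for some semilinear damped hyperbolic problems*, Arch. Ration. Mech. Anal. 100 (1988).

[LT] I. Lasiecka, D. Tataru, *Uniform boundary stabilization of semilinear wave equations with nonlinear boundary damping*, Differential Integral Equations 6 (1993).

[LTo] I. Lasiecka, D. Toundykov, *Energy decay rates for the semilinear wave equation with nonlinear localized damping and source terms*, Nonlinear Anal. 64 (2006).

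[N] M. Nakao, *Decay of solutions of the wave equation with a local nonlinear dissipation*, Math. Ann. 305 (1996).

[NTV] F. Nazarov, S. Treil, A. Volberg, *Weak type estimates and Cotlar inequalities for Calderón–Zygmund operators on nonhomogeneous spaces*, Int. Math. Res. Not. (1998).

[R] J. Ralston, *Gaussian beams and the propagation of singularities*, in *Studies in Partial Differential Equations*, MAA Stud. Math. 23, 1982.

[RT] J. Rauch, M. Taylor, *Exponential decay of solutions to hyperbolic equations in bounded domains*, Indiana Univ. Math. J. 24 (1974).

[Te] L. R. Tcheugoué Tébou, *Stabilization of the wave equation with localized nonlinear damping*, J. Differential Equations 145 (1998).

[To] D. Toundykov, *Optimal decay rates for solutions of a nonlinear wave equation with localized nonlinear dissipation of unrestricted growth and critical exponent source terms under mixed boundary conditions*, Nonlinear Anal. 67 (2007).

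[Z] M. Zworski, *Semiclassical Analysis*, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.
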